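\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{theorem}[definition]{\sc Theorem}
\newtheorem{lemma}[definition]{\sc Lemma}
\newtheorem{proposition}[definition]{\sc Proposition}
\newtheorem{corollary}[definition]{\sc Corollary}
\numberwithin{equation}{section}
\renewcommand{\d}{\text{\rm d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\ub}{\bar u}

\begin{document}

\title[Convergence for locally damped waves]{Convergence to non-isolated
equilibria\\ for locally damped wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Damped wave equation, localized damping, non-isolated equilibria,
geometric control condition, \L ojasiewicz-Simon inequality}
\subjclass[2020]{\emph{Primary}: 35B40; \emph{Secondary}: 35L71, 35B35}

\begin{abstract}
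Semilinear wave equations and systems with an analytic potential are studied on
a compact manifold of dimension $N=2$ or $3$, when the damping acts only on part
of the manifold. The main result is that every bounded finite-energy solution
converges to a single equilibrium, with no assumption on the set of equilibria.
Under the geometric control condition, this holds for every energy-subcritical
polynomial growth. Geometric control can be replaced by the decay of smooth
linear waves like $t^{-\beta}$ with $\beta>N-1$, the growth exponent being less
than $5-4/\beta$ if $N=3$. For example, any nontrivial smooth damping on a closed
negatively curved surface is allowed. The proof applies the
\L ojasiewicz-Simon inequality to a time average of the solution. It also shows
that an equilibrium is stable if and only if it locally minimizes the energy.
\end{abstract}

\maketitle

\section{Introduction}

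Let $\Omega$ be a smooth, compact, connected Riemannian manifold of dimension
$N\in\{2,3\}$, whose boundary may be empty. This paper deals with the damped wave
equation for an unknown $u$ with values in $\R^n$, $n\ge1$,
\begin{alignat}{2}
u_{tt}+\gamma(x)u_t-\Delta u+f(x,u)&=0 \quad&&\mbox{in }\Omega\times(0,\infty),
\label{eq}\\
u&=0&&\mbox{on }\partial\Omega\times(0,\infty),\label{bc}\\
(u,u_t)|_{t=0}&=U_0\quad&&\mbox{in }X:=H^1_0(\Omega)\times L^2(\Omega).\label{ic}
\end{alignat}
The damping is only assumed to satisfy
\begin{equation}\label{hyp:g}
\gamma\in L^\infty(\Omega),\quad \gamma\ge0,\quad
\gamma>0\ \mbox{ a.e.\ in some nonempty open set }\omega .
\end{equation}
The nonlinearity is $f=\nabla_uF$, where $F:\Omega\times\R^n\to\R$ is analytic in
$u$. By this we mean that $F$ extends to a $C^\infty$ function on
$\Omega\times\mathcal O$, holomorphic in the second variable, for some open
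neighborhood $\mathcal O$ of $\R^n$ in $\mathbb C^n$. We assume that, for some $p>1$
($p<5$ if $N=3$),
\begin{equation}\label{hyp:f}
|\nabla_uf|\le C(1+|u|)^{p-1},\quad |\nabla_xf|\le C(1+|u|)^p
\ \mbox{ on }\Omega\times\R^n,\qquad f(\cdot,0)=0\ \mbox{ on }\partial\Omega .
\end{equation}
The energy of $U=(u,u_t)$ is
$$
E(U):=\frac12\int_\Omega|u_t|^2\,\d x+J(u),\qquad
J(u):=\int_\Omega\Big(\frac12|\nabla u|^2+F(x,u)\Big)\d x ,
$$
and it is dissipated at the rate $\int_\Omega\gamma|u_t|^2\,\d x$. Critical points
of $J$ in $H^1_0(\Omega)$ are called \emph{equilibria}. They need not be isolated.
For instance, if $u$ is complex valued and $f(u)=(|u|^2-\lambda)u$, then every
nonzero equilibrium lies on a circle of equilibria. We ask whether every bounded
solution converges to \emph{one} equilibrium.

When $\gamma$ is a positive constant, an affirmative answer was given by
Jendoubi~\cite{Je} and by Haraux and Jendoubi~\cite{HJ99} (see also~\cite{HJ15}).
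They used the gradient inequality of \L ojasiewicz~\cite{Lo} and Simon~\cite{Si}.
Analyticity cannot be replaced by smoothness, as Jendoubi and
Pol\'a\v cik~\cite{JP} showed. Convergence results for dissipative boundary
conditions can be found in~\cite{WZ,JiLi}, and the theory of Hale and
Raugel~\cite{HR92} applies when linearizations have at most one neutral direction.

For a damping localized in the interior, the theory developed by
Zuazua~\cite{Zu}, by Dehman, Lebeau and Zuazua~\cite{DLZ} and by Joly and
Laurent~\cite{JL13} (see also~\cite{LaLo}) concerns stabilization to zero and
global attractors. It relies on the \emph{geometric control condition} (GCC) of
Bardos, Lebeau and Rauch~\cite{BLR}: all generalized geodesics enter, within a
fixed time, an open set on which $\gamma$ is bounded away from zero. The result
closest to our question is the following consequence of~\cite{JL13}.

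\begin{proposition}[Approach to the set of equilibria~\cite{JL13}]\label{P:JL}
Let $N=3$ and $n=1$. Assume GCC and $\liminf_{|u|\to\infty}f(x,u)/u>0$ uniformly in
$x$. Then the distance in $X$ from any solution to the set
$\{(\phi,0)\colon J'(\phi)=0\}$ tends to zero.
\end{proposition}

This does not prevent a solution from drifting forever along a continuum of
equilibria. To the best of our knowledge, the question of convergence has remained
open even under GCC. Without GCC much less is known. Joly and Laurent~\cite{JL20}
proved stabilization to zero for defocusing equations in some such geometries.
When linear waves decay like $t^{-\beta}$, their argument requires $\beta>2p$.

The purpose of this paper is to prove convergence, both under GCC and beyond it.
Let $S(t)$ be the group on $X$ which solves $z_{tt}+\gamma z_t-\Delta z+z=0$ with
the Dirichlet condition. Our only geometric hypothesis is that
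\begin{equation}\label{hyp:D}
\|S(t)Z\|_X\le C(1+t)^{-\beta}\|Z\|_{H^2\times H^1}
\quad\mbox{for } t\ge0,\ Z\in(H^2\cap H^1_0)\times H^1_0 ,
\end{equation}
where
\begin{equation}\label{hyp:b}
\beta>N-1,\qquad\mbox{and}\qquad p<5-\frac4\beta\quad\mbox{if }N=3 .
\end{equation}

\begin{theorem}[Convergence to a single equilibrium]\label{T:conv}
Assume \eqref{hyp:g}--\eqref{hyp:b}. Let $U=(u,u_t)$ be a global solution of
\eqref{eq}--\eqref{ic} with $\sup_{t\ge0}\|U(t)\|_X<\infty$. Then there is an
equilibrium $\phi$ such that
$$
U(t)\to(\phi,0)\quad\mbox{strongly in }X\ \mbox{ as }t\to\infty .
$$
Moreover, $\|u(t)-\phi\|_{L^2(\Omega)}\le C(1+t)^{-\mu}$ for some $C,\mu>0$.
\end{theorem}

Condition \eqref{hyp:b} puts no restriction on $p$ if $N=2$, and it always admits
cubic nonlinearities if $N=3$. Known linear estimates give the following.

\begin{corollary}\label{C:ex}
Assume \eqref{hyp:g}, \eqref{hyp:f} and $F(x,u)\ge c|u|^2-C$ with $c>0$. Then
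\emph{every} solution converges to a single equilibrium in each of the following
cases\/{\rm :}
\begin{enumerate}
\item[(i)] GCC holds {\rm (}in the setting of~\cite{BLR}{\rm )}.
\item[(ii)] $\Omega$ is a closed surface of negative curvature and
$\gamma\in C^\infty(\Omega)$, $\gamma\not\equiv0$.
\item[(iii)] $\Omega=(\R/\pi\mathbb Z)^2$ and $\gamma(x)=|\sin x_1|^\sigma$ with
$\sigma>0$.
\end{enumerate}
\end{corollary}

We do not treat $p=5$ in dimension three, nor geometries with slower linear decay,
such as a flat torus with an undamped open strip.

Our starting point is the work of Akagi~\cite{Ak} on the stability of non-isolated
asymptotic profiles for fast diffusion. There the \L ojasiewicz-Simon inequality
is centered at the equilibrium under study and is used from the initial time on, to
bound the displacement of any nearby orbit in a weak norm. A smoothing estimate
moves the orbit from the energy space into the class of bounded functions, where the
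inequality is valid. Closeness in the energy norm is recovered only at the end,
from the decrease of the energy.

Two difficulties arise when this scheme is applied to \eqref{eq}. First, waves are
not smoothed. Second, the dissipation does not dominate the velocity. If GCC
fails, high frequencies may retain their energy for arbitrarily long times, even in
the linear case, so no differential inequality of \L ojasiewicz type can be
expected for $E$. We overcome both by replacing $u$ with its time average $\ub$,
defined by
$$
\ub_t+\ub=u,\qquad \ub(0)=\phi .
$$
The average stays close to $\phi$ in $H^2(\Omega)$, and it solves \eqref{eq} up to a
superlinear error. Its energy gives little weight to high frequencies, so that
their contribution is integrable in time by \eqref{hyp:D}. Low frequencies are
detected by the damping through elliptic unique continuation. These facts hold only
with a memory term, and we combine them in a weighted $L^2$ norm in time.
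Energies of smoothed solutions are familiar from the $I$-method~\cite{CKSTT}.
Deducing finite length from a weighted $L^2$ bound is a device found
in~\cite{CM}, and decaying perturbations of analytic gradient systems were treated
in~\cite{CJ}.

The same estimate identifies the stable equilibria.

\begin{definition}[Stability of equilibria]\label{D:st}
An equilibrium $\phi$ is \emph{stable} if, for every $\vep>0$, all solutions
starting sufficiently close to $(\phi,0)$ in $X$ are global and remain within
distance $\vep$ of $(\phi,0)$ for $t\ge0$.
\end{definition}

\begin{theorem}[Stability criterion]\label{T:st}
Assume \eqref{hyp:g}--\eqref{hyp:b}. An equilibrium, isolated or not, is stable
if and only if it is a local minimizer of $J$ in $H^1_0(\Omega)$.
\end{theorem}

This is the counterpart of Akagi's results~\cite{Ak} for fast diffusion and of the
theorem of Absil and Kurdyka~\cite{AK} for finite-dimensional gradient flows.

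The paper has five sections. Section~\ref{S:P} contains preliminary facts and the
basic properties of the average. Section~\ref{S:M} establishes the displacement
estimate and deduces Theorem~\ref{T:conv}. That deduction uses a description of
limit sets, which is proved in Section~\ref{S:L}. Theorem~\ref{T:st} is proved in
Section~\ref{S:S}. The appendix derives the form of the \L ojasiewicz-Simon
inequality that we need.

\bigskip
\noindent{\bf Notation.}
Function spaces are $\R^n$-valued, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and
the inner product of $L^2(\Omega)$, and $H^1_0=H^1$ if $\partial\Omega=\emptyset$. We
write $f(u)=f(\cdot,u)$ and $f'(u)=\nabla_uf(\cdot,u)$. Let $\Lambda=1-\Delta$ with
the Dirichlet condition, and set
$$
\HH^a:=D(\Lambda^{a/2}),\qquad X^a:=\HH^{1+a}\times\HH^a\quad(|a|\le1),
$$
with negative orders defined by duality. Thus $\HH^1=H^1_0$,
$\HH^2=H^2\cap H^1_0\subset C(\Omega)$ and $X^0=X$. Finally,
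$c_-:=\max\{-c,0\}$. Hypotheses \eqref{hyp:g}--\eqref{hyp:b} are in force from now on.

\section{Preliminaries and Lemmas}\label{S:P}

\subsection{Preliminaries}

\begin{definition}
A \emph{solution} on an interval $I$ is a function $U=(u,u_t)\in C(I;X)$ satisfying
\eqref{eq} in $\HH^{-1}$ and such that, if $N=3$,
$u\in L^4_{\rm loc}(I;L^{12}(\Omega))$.
\end{definition}

The local theory is standard (see~\cite[\S2]{JL13}). If $N=2$, then
$f:\HH^1\to L^2$ is Lipschitz on bounded sets. If $N=3$, the usual contraction
argument rests on the Strichartz estimate~\cite{BLP,BSS}
$$
\|z\|_{L^4(0,1;L^{12})}\le C\big(\|(z,z_t)(0)\|_X+\|z_{tt}-\Delta z\|_{L^1(0,1;L^2)}\big)
$$
and on the bound
$\|f(u)-f(\tilde u)\|\le C(1+\|u\|_{L^{12}}+\|\tilde u\|_{L^{12}})^{p-1}\|u-\tilde u\|_{L^6}$,
in which $p-1<4$. In both cases there is a unique maximal solution, in both time
directions, and it depends continuously on $U_0$. It exists, with a bound on its
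$L^4L^{12}$ norm if $N=3$, on an interval whose length depends only on
$\|U_0\|_X$. Moreover,
\begin{equation}\label{EI}
\frac{\d}{\d t}E(U(t))=-\|\sqrt\gamma\,u_t(t)\|^2 .
\end{equation}
Equilibria belong to $\HH^2$ by elliptic regularity.

Let $\varrho=12$ if $N=3$, and let $\varrho\ge12$ be large if $N=2$. By
\eqref{hyp:b} we can fix $\varrho$ and $s$ so that
\begin{equation}\label{s}
s_0:=\frac{N(p-1)}\varrho<s<1-\frac1\beta .
\end{equation}
We set
$$
b:=\beta(1-s)>1,\qquad k(t):=(1+t)^{-b}.
$$
If $|I|\le1$ and $U$ is a solution with $\sup_I\|U\|_X\le B$, then
\begin{equation}\label{Str}
\int_I\|u(t)\|_{L^\varrho}^{p-1}\,\d t\le C_B .
\end{equation}
This follows from Sobolev's inequality if $N=2$ and from the local theory if $N=3$.
The inequalities of H\"older and Sobolev also give
\begin{equation}\label{prod}
\|\chi z\|\le C\|\chi\|_{L^{N/s}}\|z\|_{\HH^s}.
\end{equation}

The generator $(z_0,z_1)\mapsto(z_1,-\Lambda z_0-\gamma z_1)$ of $S(t)$ is an
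isomorphism from $X^1$ onto $X$ and from $X$ onto $X^{-1}$, and it commutes with
$S(t)$. Hence $S(t)$ is a group on $X^{\pm1}$, it is uniformly bounded there for
$t\ge0$, and \eqref{hyp:D} also holds from $X$ to $X^{-1}$. By interpolation, $S(t)$
is uniformly bounded on each $X^a$ for $t\ge0$, and
\begin{equation}\label{dec}
\|S(t)\|_{X^a\to X^{a'}}\le C(1+t)^{-\beta(a-a')}
\quad\mbox{if } 0\le a'\le a\le1\ \mbox{ or } -1\le a'\le a=0 .
\end{equation}
In particular, $\|S(t)\|_{X\to X^{s-1}}\le Ck(t)$.

We shall use the following classical theorem.

\begin{proposition}[Elliptic unique continuation~\cite{Ar}]\label{P:UC}
Let $w$ be a vector-valued $H^2_{\rm loc}$ function on a connected smooth Riemannian
manifold, with $|\Delta w|\le C|w|$ a.e. If $w$ vanishes on a nonempty open set,
then $w\equiv0$.
\end{proposition}

\subsection{Lemmas}

Fix an equilibrium $\phi$, and put $\Phi:=(\phi,0)$, $V:=f'(\phi)$ and
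$L:=-\Delta+V$. The operator $L$ is self-adjoint with compact resolvent. The first
lemma is a known variant of Simon's inequality (cf.~\cite{Si,HJ99,FS}), and it is
proved in the appendix.

\begin{lemma}[\L ojasiewicz-Simon inequality]\label{L:LS}
There exist $\kappa\in(1,2)$ and $C,\rho>0$ such that
\begin{equation}\label{LS}
|J(w)-J(\phi)|\le C\|J'(w)\|_{\HH^{-1}}^\kappa
\quad\mbox{whenever }\ \|w-\phi\|_{\HH^2}\le\rho .
\end{equation}
\end{lemma}

The next lemma says that the damping detects a linear wave up to a small multiple of
a stronger norm. It needs no geometric condition.

\begin{lemma}[Observation of low frequencies]\label{L:obs}
For every $\vep>0$ there are $T_\vep,C_\vep>0$ with the following property. If
$Z=(v,v_t)\in C([t-T_\vep,t];X)$ solves $v_{tt}+\gamma v_t+Lv=G$ with
$G\in L^1(t-T_\vep,t;L^2)$, then
$$
\|v(t)\|\le\vep\|Z(t)\|_{X^{s-1}}
+C_\vep\int_{t-T_\vep}^t\big(\|\sqrt\gamma\,v\|+\|G\|\big)\d\tau .
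$$
\end{lemma}

\begin{proof}
We may take $t=0$. The homogeneous equation generates a group on $X^{-1}$, since it
is a bounded perturbation of the equation for $S(t)$. For $Y\in X^{-1}$, let $z_Y$
be its solution with data $Y$ at time $0$. We claim that, for some integer $j$,
\begin{equation}\label{ehr}
\|Y\|_{X^{-1}}\le\vep\|Y\|_{X^{s-1}}+j\int_{-j}^0\|\sqrt\gamma\,z_Y\|\,\d\tau
\quad\mbox{for all }Y\in X^{s-1}.
\end{equation}
Otherwise there are $Y_j$ with $\|Y_j\|_{X^{-1}}=1$ and $\|Y_j\|_{X^{s-1}}<1/\vep$
for which the integral is less than $1/j$. As $s>0$, a subsequence converges in
$X^{-1}$ to some $Y=(z_0,z_1)\ne0$, and $\gamma z_Y=0$ for $\tau\le0$. Hence
$\partial_\tau^2z_Y+Lz_Y=0$ for $\tau<0$. For large $\lambda>0$,
$$
\int_{-\infty}^0e^{\lambda\tau}z_Y(\tau)\,\d\tau=(\lambda^2+L)^{-1}(\lambda z_0-z_1),
$$
so $\gamma(\lambda^2+L)^{-1}(\lambda z_0-z_1)=0$. By analytic continuation this holds
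for all complex $\lambda$ with $-\lambda^2\notin\sigma(L)$. Separating the even and
odd parts in $\lambda$, we get $\gamma(L-\xi)^{-1}z_i=0$ for $i=0,1$ and all
$\xi\notin\sigma(L)$. Taking residues gives $\gamma Pz_i=0$ for every eigenprojection
$P$ of $L$. Then $Pz_i=0$ by Proposition~\ref{P:UC}. Thus $Y=0$, a contradiction.

Now apply \eqref{ehr} to $Y=Z(0)$, with $T_\vep=j$. Duhamel's formula gives
$\sup_{[-j,0]}\|v-z_Y\|\le C_j\int_{-j}^0\|G\|\,\d\tau$, and the lemma follows.
\end{proof}

We now introduce the average. Let $U$ be a solution on $[0,T]$ such that
\begin{equation}\label{near}
\|U(t)-\Phi\|_X\le\delta\le1\quad\mbox{for all }t\in[0,T],
\end{equation}
and put $\zeta_0:=\|U(0)-\Phi\|_X$. Define
$$
\ub(t):=\phi+\int_0^te^{\tau-t}\big(u(\tau)-\phi\big)\d\tau,\qquad
v:=\ub_t=u-\ub,\qquad Z:=(v,v_t).
$$
Define the error $r$ and the Taylor remainder $h$ by
\begin{equation}\label{ub}
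\ub_{tt}+\gamma\ub_t-\Delta\ub+f(\ub)=-r,\qquad
h:=f(\ub+v)-f(\ub)-f'(\ub)v .
\end{equation}
The quantity to be estimated is
$$
m(t):=\|v(t)\|_{\HH^s}+\|v_t(t)\|_{\HH^{s-1}}+\|r(t)\| .
$$
From here to the end of the proof of Proposition~\ref{P:trap}, constants may depend
on $\phi$ but not on $U$, $T$ or $\delta$.

\begin{lemma}[Properties of the average]\label{L:av}
There exist $\delta_0>0$ and $\nu\in(0,1]$ such that the following hold whenever
\eqref{near} is satisfied with $\delta\le\delta_0$.
\begin{enumerate}
\item[(i)] On $[0,T]$ we have
$\|\ub-\phi\|_{\HH^2}+\|Z\|_X+\|r\|\le C\delta$ and
$\|\ub-\phi\|_{\HH^2}\le\rho$. Moreover, $\|Z(0)\|_X+\|r(0)\|\le C\zeta_0$.
\item[(ii)] The functions $r$ and $v$ solve
\begin{equation}\label{sys}
r_t+r=h,\qquad v_{tt}+\gamma v_t-\Delta v+f'(\ub)v=r-h .
\end{equation}
\item[(iii)] If $0\le\sigma\le t\le\min\{\sigma+1,T\}$, then
$$
m(t)\le Cm(\sigma)\quad\mbox{and}\quad
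\int_\sigma^t\|h\|\,\d\tau\le C\delta^\nu m(\sigma).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\|\ub-\phi\|_{\HH^1}\le\delta$. Since $v=u-\ub$ and $v_t=u_t-v$, we get
$\|Z\|_X\le C\delta$ and $\|Z(0)\|_X\le C\zeta_0$. The function
$y:=v_t+\gamma v-\Delta\ub\in C^1([0,T];\HH^{-1})$ satisfies $y_t+y=-f(u)$ by
\eqref{eq}. As $\ub(0)=\phi$ and $\Delta\phi=f(\phi)$, it follows that
$$
y(t)+f(\phi)=e^{-t}(v_t+\gamma v)(0)-\int_0^te^{\tau-t}\big(f(u)-f(\phi)\big)\d\tau .
$$
By \eqref{s}--\eqref{prod}, $\int_I\|f(u)-f(\phi)\|\,\d\tau\le C\delta$ for all
intervals $I\subset[0,T]$ with $|I|\le1$. Hence $y+f(\phi)$ is continuous in $L^2$
and has norm at most $C\delta$. The identity
$$
-\Delta(\ub-\phi)=y+f(\phi)-v_t-\gamma v
$$
then shows that $\ub\in C([0,T];\HH^2)$ and $\|\ub-\phi\|_{\HH^2}\le C\delta$. In
particular $\ub$ is uniformly bounded. Since $r=-y-f(\ub)$, we obtain
$\|r\|\le C\delta$ and $r(0)=-(v_t+\gamma v)(0)$. This proves (i) for small
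$\delta_0$. Furthermore, $r_t+r=f(u)-f(\ub)-f'(\ub)v=h$. Subtracting \eqref{ub}
from \eqref{eq} gives the second equation of (ii).

To prove (iii), let $I=[\sigma,t]$ and $p_0:=\min\{p,2\}$. Taylor's formula for
$|v|\le1$ and \eqref{hyp:f} for $|v|\ge1$ give
$|h|\le C(|v|^{p_0-1}+|v|^{p-1})|v|$. Put
$\varrho_1:=\max\{2,N(p-1)/s\}<\varrho$. By \eqref{prod},
$$
\|h\|\le C\big(\|v\|_{L^{\varrho_1}}^{p_0-1}+\|v\|_{L^{\varrho_1}}^{p-1}\big)\|v\|_{\HH^s}.
$$
For some $\vartheta\in(0,1]$, interpolation yields
$$
\|v\|_{L^{\varrho_1}}\le\|v\|^\vartheta\|v\|_{L^\varrho}^{1-\vartheta}
\le C\delta^\vartheta(1+\|u\|_{L^\varrho}).
$$
With $\nu:=\vartheta(p_0-1)$, \eqref{Str} therefore implies
$$
\int_I\|h\|\,\d\tau\le C\delta^\nu\sup_Im .
$$
On the other hand, apply Duhamel's formula to \eqref{sys}, using the boundedness of
$S(t)$ on $X^{s-1}$, and then Gronwall's inequality. This gives
$\sup_Im\le Cm(\sigma)+C\int_I\|h\|\,\d\tau$. For small $\delta_0$, the last two
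inequalities yield (iii).
\end{proof}

\section{Proof of Theorem \ref{T:conv}}\label{S:M}

We keep the notation of Lemma~\ref{L:av} and consider the energy of the average,
$$
e(t):=\frac12\|v(t)\|^2+J(\ub(t))-J(\phi).
$$
Testing \eqref{ub} by $v$, we get
\begin{equation}\label{e'}
e'=-\|\sqrt\gamma\,v\|^2-(r,v),\qquad e(0)\le\zeta_0^2 .
\end{equation}
Equation \eqref{ub} also reads $J'(\ub)=-v_t-\gamma v-r$, so
$\|J'(\ub)\|_{\HH^{-1}}\le Cm$. By Lemma~\ref{L:av}(i), inequality \eqref{LS}
applies to $\ub$, and $m\le C\delta$. Hence
\begin{equation}\label{eLS}
|e(t)|\le Cm(t)^\kappa\quad\mbox{on }[0,T].
\end{equation}
Since $b>1$ and $1<\kappa<2$, we can fix $\alpha$ with
\begin{equation}\label{alpha}
\frac12<\alpha<\min\Big\{1,\ b-\frac12,\ \frac1{2-\kappa}-\frac12\Big\}.
\end{equation}

The following estimate is the heart of the paper. Its constants do not depend on $T$.

\begin{proposition}[Displacement near an equilibrium]\label{P:trap}
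After decreasing $\delta_0$, every solution satisfying \eqref{near} with
$\delta\le\delta_0$ obeys
\begin{gather}
\|u(T)-\phi\|\le C\zeta^{1-\frac1{2\alpha}},\qquad
\zeta:=\big(\zeta_0^2+e(T)_-\big)^{1/2},\label{disp}\\
\int_0^{T/2}(1+t)^{2\alpha}m(t)^2\,\d t\le C.\label{wt}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: a weighted norm.} For $R\ge1$ set
$$
\ell(t):=R+\min\{t,T-t\},\qquad [\chi]:=\|\ell^\alpha\chi\|_{L^2(0,T)}.
$$
If $\chi$ takes values in $L^2(\Omega)$, then $[\chi]$ stands for $[\,\|\chi\|\,]$.
Write $(k*\chi)(t)=\int_0^tk(t-\sigma)\chi(\sigma)\,\d\sigma$. With constants
independent of $R$ and $T$,
\begin{equation}\label{w}
\|\chi\|_{L^1(0,T)}\le CR^{\frac12-\alpha}[\chi],\qquad
[k]\le CR^\alpha,\qquad [k*\chi]\le C[\chi].
\end{equation}
The first bound is the Cauchy-Schwarz inequality. The second follows from
$\ell(t)\le R(1+t)$ and $b-\alpha>1/2$. For the third, use
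$\ell(t)^\alpha\le\ell(\sigma)^\alpha+|t-\sigma|^\alpha$ and Young's inequality to get
$$
[k*\chi]\le\|k\|_{L^1(0,\infty)}[\chi]
+\|t^\alpha k\|_{L^2(0,\infty)}\|\chi\|_{L^1(0,T)}.
$$

\emph{Step 2: the nonlinear errors.} We claim that
\begin{equation}\label{kh}
k*\|h\|\le C\delta^\nu\big(m(0)k+k*m\big).
\end{equation}
By Lemma~\ref{L:av}(iii) with $\sigma=0$, the part of the convolution over
$[0,\min\{1,t\}]$ is at most $C\delta^\nu m(0)k(t)$. If $t>1$, insert
$1=\int_{\tau-1}^\tau\d\sigma$ and use Fubini's theorem to obtain
$$
\int_1^tk(t-\tau)\|h(\tau)\|\,\d\tau
\le C\int_0^tk(t-\sigma)\int_\sigma^{\min\{\sigma+1,t\}}\|h\|\,\d\tau\,\d\sigma
\le C\delta^\nu(k*m)(t).
$$
This proves \eqref{kh}. By \eqref{sys}, $\|r\|\le C\zeta_0k+Ck*\|h\|$ and
\begin{equation}\label{veq}
v_{tt}+\gamma v_t+Lv=G:=r-h+\big(V-f'(\ub)\big)v ,
\end{equation}
where $\|G\|\le\|r\|+\|h\|+C\delta m$. Consequently \eqref{w} and \eqref{kh} give
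\begin{equation}\label{B}
[r]+[\,k*\|G\|\,]\le CB,\qquad B:=R^\alpha\zeta_0+\delta^\nu[m].
\end{equation}

\emph{Step 3: the dissipation controls $m$.} Write \eqref{veq} as
$v_{tt}+\gamma v_t+\Lambda v=(1-V)v+G$. Duhamel's formula and \eqref{dec} give
$$
\|Z\|_{X^{s-1}}\le C\big(\zeta_0k+k*\|v\|+k*\|G\|\big).
$$
Hence, for some constant $C_1$,
\begin{equation}\label{mv}
[m]\le C_1[v]+CB .
\end{equation}
Apply Lemma~\ref{L:obs} to \eqref{veq} with $\vep=1/(2C_1)$. For $t\ge T_\vep$ it gives
$$
\|v(t)\|\le\vep m(t)+\frac{C_\vep}{k(T_\vep)}\,
\big(k*(\|\sqrt\gamma\,v\|+\|G\|)\big)(t).
$$
For $t\le T_\vep$, iterating Lemma~\ref{L:av}(iii) gives
$\|v(t)\|\le C\zeta_0k(t)$. Thus
$[v]\le\vep[m]+C[\sqrt\gamma\,v]+CB$. Insert this in \eqref{mv}, and decrease
$\delta_0$ so as to absorb the term $\delta^\nu[m]$ in $B$. We obtain
\begin{equation}\label{mD}
[m]\le C[\sqrt\gamma\,v]+CR^\alpha\zeta_0 .
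\end{equation}

\emph{Step 4: use of the \L ojasiewicz-Simon inequality.} Multiply \eqref{e'} by
$\ell^{2\alpha}$ and integrate by parts. Since $\ell(0)=\ell(T)=R$ and
$|\ell'|\le1$,
$$
[\sqrt\gamma\,v]^2\le R^{2\alpha}\zeta^2
+2\alpha\int_0^T\ell^{2\alpha-1}|e|\,\d t+[r][v].
$$
By \eqref{eLS} and H\"older's inequality,
$$
\int_0^T\ell^{2\alpha-1}|e|\,\d t
\le C[m]^\kappa\Big(\int_0^T\ell^{\,2\alpha-\frac2{2-\kappa}}\,\d t\Big)^{1-\frac\kappa2}
\le C[m]^\kappa ,
$$
because $2\alpha-\frac2{2-\kappa}<-1$ by \eqref{alpha}. Together with \eqref{B} and
\eqref{mD}, this yields
$$
[m]^2\le CR^{2\alpha}\zeta^2+C[m]^\kappa+CR^\alpha\zeta[m]+C\delta^\nu[m]^2 .
$$
Decrease $\delta_0$ again to absorb the last term, and also so that $\zeta\le1$,
which is possible by \eqref{eLS}. As $\kappa<2$, Young's inequality gives
\begin{equation}\label{fin}
[m]\le C(R^\alpha\zeta+1)\quad\mbox{for every }R\ge1 .
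\end{equation}
The choice $R=1$ proves \eqref{wt}. Next choose $R=\zeta^{-1/\alpha}$, or let
$R\to\infty$ if $\zeta=0$. Then \eqref{w} and \eqref{fin} give
$$
\int_0^Tm\,\d t\le C\zeta^{1-\frac1{2\alpha}} .
$$
By Lemma~\ref{L:av}(iii), $m(T)\le C\int_{T-1}^Tm\,\d t$ if $T\ge1$, and
$m(T)\le C\zeta_0$ otherwise. Since $u(T)-\phi=v(T)+\int_0^Tv\,\d t$, we obtain
\eqref{disp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conv}]
By Proposition~\ref{P:lim} below, the orbit of $U$ is precompact in $X$, and each of
its limit points is of the form $(\psi,0)$ with $\psi$ an equilibrium. In particular
$\|u_t(t)\|\to0$. By \eqref{EI}, $J$ takes the same value at all these equilibria.
Choose one of them, $\phi$, and times $t_j\to\infty$ with
$U(t_j)\to\Phi=(\phi,0)$.

Suppose that $U(t)$ does not converge to $\Phi$. Then there is
$\delta\in(0,\delta_0]$ such that, for all large $j$, there is a first $T_j>0$ with
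$\|U(t_j+T_j)-\Phi\|_X=\delta$. Along a subsequence, $U(t_j+T_j)\to(\psi,0)$, where
$$
J(\psi)=J(\phi),\qquad \|\psi-\phi\|_{\HH^1}=\delta .
$$
Let $\ub_j$, $v_j$ and $e_j$ be associated with the solution $U(t_j+\cdot)$ on
$[0,T_j]$. Since $\partial_tv_j+v_j=u_t(t_j+\cdot)$, we have
$$
\|v_j(T_j)\|\le\|u(t_j)-\phi\|+\sup_{t\ge t_j}\|u_t(t)\|\to0 .
$$
So $\ub_j(T_j)\to\psi$ in $L^2$. This sequence is bounded in $\HH^2$, hence it
converges in $\HH^1$, and $e_j(T_j)\to J(\psi)-J(\phi)=0$. Now \eqref{disp} gives
$\|u(t_j+T_j)-\phi\|\to0$. Thus $\psi=\phi$, a contradiction.

It remains to prove the rate. After a shift of time, \eqref{near} holds with
$\delta=\delta_0$ for every $T$. Letting $T\to\infty$ in \eqref{wt}, we get
$\int_0^\infty(1+t)^{2\alpha}m^2\,\d t<\infty$. Since $\ub(t)\to\phi$,
Lemma~\ref{L:av}(iii) gives, for $t\ge1$,
$$
\|u(t)-\phi\|\le m(t)+\int_t^\infty m\,\d\tau
\le C\int_{t-1}^\infty m\,\d\tau\le Ct^{\frac12-\alpha}.\qedhere
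$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:ex}]
All solutions are global and bounded by \eqref{EI}. In case (i), $S(t)$ decays
exponentially~\cite{BLR}, so \eqref{hyp:D} holds for every $\beta$. In case (ii), the
energy of linear waves with $H^2\times H^1$ data decays
exponentially~\cite{Jin,DJN}. In case (iii), its square root decays like
$t^{-\beta}$ with $\beta=1+2/\sigma>1$~\cite{LeLe}.

The last two results concern the equation $z_{tt}+\gamma z_t-\Delta z=0$, without
the term $+z$. This makes no difference. Indeed, by~\cite{BT}, in the form
of~\cite[Proposition 2.4]{AL}, decay at the rate $t^{-\beta}$ for the equation with
the term $+cz$, $c\in\{0,1\}$, is equivalent to
$$
\|(-\Delta+c-\tau^2+i\tau\gamma)^{-1}\|_{L^2\to L^2}\le C|\tau|^{\frac1\beta-1}
\quad\mbox{for large real }|\tau| .
$$
When $\beta>1$, a Neumann series shows that this bound does not depend on $c$.
\end{proof}

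\section{Limit sets of bounded solutions}\label{S:L}

This section proves the following statement, used above. Its proof is independent of
Section~\ref{S:M}.

\begin{proposition}\label{P:lim}
The orbit $\{U(t)\colon t\ge0\}$ of a bounded global solution is precompact in $X$.
Each of its limit points as $t\to\infty$ is of the form $(\psi,0)$ with $\psi$ an
equilibrium.
\end{proposition}

We follow the strategy of Joly and Laurent~\cite{JL13,JL20}: asymptotic smoothing,
then analyticity in time as in Hale and Raugel~\cite{HR03}, then unique
continuation. To reach the range \eqref{hyp:b}, we split frequencies in time rather
than in space and use a parameter argument in the spirit of Angenent~\cite{An}.
Put $g(u):=f(u)-u$, so that
\begin{equation}\label{duh}
U(t)=S(t-\sigma)U(\sigma)-\int_\sigma^tS(t-\tau)\big(0,g(u(\tau))\big)\d\tau .
\end{equation}

\begin{lemma}[Gain of regularity]\label{L:gain}
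Let $0\le a<1$ and $c:=\min\{1,1-s_0+a\}$. If a solution is bounded in $X^a$ on an
interval, then $\int_I\|g(u)\|_{\HH^c}\,\d t$ is bounded uniformly over all
subintervals $I$ with $|I|\le1$.
\end{lemma}

\begin{proof}
By \eqref{hyp:f}, $|g(u)|+|\nabla g(u)|\le C(1+|u|)^{p-1}(1+|u|+|\nabla u|)$, and
$g(u)$ has zero trace. The last factor is bounded in $L^{2N/(N-2a)}$. By H\"older's
inequality and \eqref{Str}, $g(u)$ is bounded in $L^1(I;W^{1,q}_0)$, where
$$
\frac1q=\frac{p-1}\varrho+\frac12-\frac aN=\frac12+\frac{s_0-a}N<1 .
$$
Sobolev's embedding $W^{1,q}_0\subset\HH^c$ completes the proof.
\end{proof}

\begin{lemma}[Analyticity in time]\label{L:an}
Let $U$ be a solution on $\R$ that is bounded in $X$. Then $u$ is analytic on $\R$
with values in $W:=H^1_0\cap C(\Omega)$.
\end{lemma}

\begin{proof}
By \eqref{dec}, the first term in \eqref{duh} tends to zero in $X^{-1}$ as
$\sigma\to-\infty$. Suppose that $U$ is bounded in $X^a$, with $0\le a<1$. By
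Lemma~\ref{L:gain} and \eqref{dec}, the integral in \eqref{duh} converges as
$\sigma\to-\infty$, with a bound uniform in $t$, in every $X^{a'}$ such that
$$
0\le a'<\min\{1,1-s_0+a\}-\frac1\beta .
$$
We start from $a=0$. Since $1-s_0-1/\beta>0$, finitely many repetitions show that
$U$ is bounded in $X^a$ for every $a<1-1/\beta$. As $\beta>N-1$, we can fix
$$
\frac N2-1<a<1-\frac1\beta .
$$
Then $\HH^{1+a}\subset W$, so $u$ is bounded in $W$ and $g(u)$ is bounded in $\HH^1$.

For $t\ge0$ let $K(t)z$ be the first component of $S(t)(0,z)$, and let $K(t)=0$ for
$t<0$. By \eqref{dec}, $\|K(t)\|_{\HH^1\to W}\le C(1+t)^{-\beta(1-a)}$, which is
integrable. Moreover, $t\mapsto S(t)$ is Lipschitz in the operator norm from $X^1$
to $X$ and is bounded on $X^1$. By interpolation, $K$ is norm continuous for
$t\ge0$. Thus $K\in L^1(\R;\mathcal L(\HH^1,W))$ and
$$
u=-K*g(u),
$$
where the convolution is now taken over $\R$. In particular, $u$ is uniformly
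continuous with values in $W$.

Let $\Theta_\vep$ be a Gaussian approximate identity on $\R$, and put
$K_\vep:=K-\Theta_\vep*K$. Then $\|K_\vep\|_{L^1}\to0$ as $\vep\to0$, and
$$
\mathcal G(u)=\Theta_\vep*u,\qquad\mbox{where }\ \mathcal G(y):=y+K_\vep*g(y).
$$
Let $\mathcal W$ be the complexification of $C_b(\R;W)$. The map $y\mapsto g(y)$ is
holomorphic from a ball about $u$ in $\mathcal W$ into the complexification of
$C_b(\R;\HH^1)$. This follows from the holomorphy of $g$ and $\nabla_xg$ in the
second variable, together with $\nabla g(y)=g'(y)\nabla y+(\nabla_xg)(y)$. Fix
$\vep$ so small that $\|\mathcal G'(u)-{\rm Id}\|<1$. Then $\mathcal G$ has a
holomorphic inverse near $u$. Since $\mathcal G$ commutes with translations and $u$
is uniformly continuous,
$$
u(\cdot+z)=\mathcal G^{-1}\big((\Theta_\vep*u)(\cdot+z)\big)
\quad\mbox{for small real }z .
$$
The map $z\mapsto(\Theta_\vep*u)(\cdot+z)$ is entire with values in $\mathcal W$.
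So the right-hand side is holomorphic near $z=0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lim}]
Take $\sigma=0$ in \eqref{duh}. The first term tends to zero in $X$ by
\eqref{hyp:D} and density. By Lemma~\ref{L:gain} and \eqref{dec}, the integral is
bounded in $X^{a'}$ for $0<a'<1-s_0-1/\beta$. Hence the orbit is precompact.

By continuous dependence, every limit point lies on a solution $(w,w_t)$ which is
defined on $\R$ and contained in the limit set. Its energy is constant, so
$\gamma w_t=0$ by \eqref{EI}. By Lemma~\ref{L:an}, $w$ extends holomorphically to a
disc about any $t_0\in\R$. On that disc, analytic continuation gives
$$
\gamma w_t=0,\qquad (w_t)_{tt}-\Delta w_t+f'(w)w_t=0 .
$$
Therefore $z(\tau,x):=w_t(x,t_0+i\tau)$ solves the elliptic system
$$
z_{\tau\tau}+\Delta z=f'\big(w(t_0+i\tau)\big)z\quad\mbox{in }(-\tau_0,\tau_0)\times\Omega
$$
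for some $\tau_0>0$. The potential is bounded, and $z$ vanishes on
$(-\tau_0,\tau_0)\times\omega$. Interior regularity and Proposition~\ref{P:UC} give
$z\equiv0$. Thus $w_t\equiv0$, and $w$ is an equilibrium.
\end{proof}

\section{Stability and instability of equilibria}\label{S:S}

With Proposition~\ref{P:trap} available, both implications of Theorem~\ref{T:st}
follow the arguments of Akagi~\cite[\S3 and \S5]{Ak}.

\begin{proof}[Proof of Theorem \ref{T:st}]
Suppose that $\phi$ is a local minimizer but is not stable. Then there are
arbitrarily small $\delta\in(0,\delta_0]$, solutions $U_j=(u_j,\partial_tu_j)$ and
times $T_j>0$ such that
$$
U_j(0)\to\Phi,\qquad
\|U_j(t)-\Phi\|_X\le\delta\ \mbox{ on }[0,T_j],\qquad
\|U_j(T_j)-\Phi\|_X=\delta .
$$
We choose $\delta$ so that $J\ge J(\phi)$ on the closed $\delta$-ball about $\phi$ in
$\HH^1$. The averages remain in this ball, so their energies satisfy
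$e_j(T_j)\ge0$. By \eqref{disp}, $u_j(T_j)\to\phi$ in $L^2$. The convergence is then
also weak in $\HH^1$ and strong in $L^{p+1}$, whence
$\int_\Omega F(x,u_j(T_j))\,\d x\to\int_\Omega F(x,\phi)\,\d x$. As
$E(U_j(T_j))\le E(U_j(0))\to J(\phi)$, we deduce that
$$
\limsup_{j\to\infty}\big(\|\nabla u_j(T_j)\|^2+\|\partial_tu_j(T_j)\|^2\big)
\le\|\nabla\phi\|^2 .
$$
So $U_j(T_j)\to\Phi$ strongly in $X$, a contradiction.

Conversely, suppose that $\phi$ is not a local minimizer. There are $w\in\HH^1$
arbitrarily close to $\phi$ with $J(w)<J(\phi)$. We claim that the solution starting
from $(w,0)$ leaves the closed $\delta_0$-ball about $\Phi$. If it did not, it would
be global and bounded. By Theorem~\ref{T:conv} it would converge to some $(\psi,0)$,
where $\psi$ is an equilibrium with $J(\psi)\le J(w)<J(\phi)$. Its average would also
converge to $\psi$, so $\|\psi-\phi\|_{\HH^2}\le\rho$ by Lemma~\ref{L:av}(i). But
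then \eqref{LS} gives $J(\psi)=J(\phi)$. This contradiction proves the claim, and
$\phi$ is not stable.
\end{proof}

\appendix
\section{Derivation of \eqref{LS}}

We recall the Lyapunov-Schmidt argument of~\cite{Si}. Let $\Pi$ be the orthogonal
projection of $L^2$ onto $\ker L$. Since $\HH^2\subset C(\Omega)$, the map
$$
\mathcal N(w):=J'(w)+\Pi(w-\phi)
$$
is analytic from $\HH^2$ to $L^2$. Its derivative $L+\Pi$ at $\phi$ is an isomorphism
from $\HH^2$ onto $L^2$ and from $\HH^1$ onto $\HH^{-1}$. Let $\Psi$ be the local
analytic inverse of $\mathcal N$, so that $\Psi(0)=\phi$. The function
$\Gamma:=J\circ\Psi$ is analytic near $0$ on the finite-dimensional space $\ker L$.
By \L ojasiewicz's inequality~\cite{Lo}, there is $\kappa\in(1,2)$ such that
$|\Gamma(\xi)-\Gamma(0)|\le C|\nabla\Gamma(\xi)|^\kappa$ for small $\xi$.

For $w$ near $\phi$ in $\HH^2$, put $\xi:=\Pi(w-\phi)$ and $\tilde w:=\Psi(\xi)$. Then
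$$
J'(w)=\mathcal N(w)-\mathcal N(\tilde w)=(L+\Pi+Q)(w-\tilde w),
$$
where $Q$ is a matrix potential that is small in $L^\infty$. Hence
$\|w-\tilde w\|_{\HH^1}\le C\|J'(w)\|_{\HH^{-1}}$. On bounded subsets of $\HH^2$, the
map $J'$ is Lipschitz from the $\HH^1$ norm to the $\HH^{-1}$ norm. It follows that
$$
|J(w)-\Gamma(\xi)|\le C\|J'(w)\|_{\HH^{-1}}^2,\qquad
|\nabla\Gamma(\xi)|\le C\|J'(\tilde w)\|_{\HH^{-1}}\le C\|J'(w)\|_{\HH^{-1}} .
$$
Combining these inequalities gives \eqref{LS}.

\begin{thebibliography}{99}

\bibitem{AK} P.-A. Absil and K. Kurdyka, On the stable equilibrium points of gradient
systems, Systems Control Lett. 55 (2006), 573--577.

\bibitem{Ak} G. Akagi, Stability of non-isolated asymptotic profiles for fast
diffusion, Comm. Math. Phys. 345 (2016), 77--100; arXiv:1507.00795.

\bibitem{AL} N. Anantharaman and M. L\'eautaud, Sharp polynomial decay rates for the
damped wave equation on the torus, Anal. PDE 7 (2014), 159--214.

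\bibitem{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh
Sect. A 115 (1990), 91--107.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic
partial differential equations or inequalities of second order, J. Math. Pures Appl.
36 (1957), 235--249.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the
observation, control, and stabilization of waves from the boundary, SIAM J. Control
Optim. 30 (1992), 1024--1065.

\bibitem{BSS} M. Blair, H. Smith and C. Sogge, Strichartz estimates for the wave
equation on manifolds with boundary, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26
(2009), 1817--1829.

\bibitem{BT} A. Borichev and Y. Tomilov, Optimal polynomial decay of functions and
operator semigroups, Math. Ann. 347 (2010), 455--478.

\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon, Global existence for energy critical
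waves in 3-D domains, J. Amer. Math. Soc. 21 (2008), 831--845.

\bibitem{CJ} R. Chill and M. A. Jendoubi, Convergence to steady states in
asymptotically autonomous semilinear evolution equations, Nonlinear Anal. 53 (2003),
1017--1039.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \L ojasiewicz inequalities and
applications, Surv. Differ. Geom. 19 (2015), 63--82.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Almost
conservation laws and global rough solutions to a nonlinear Schr\"odinger equation,
Math. Res. Lett. 9 (2002), 659--682.

\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, Stabilization and control for the
subcritical semilinear wave equation, Ann. Sci. \'Ecole Norm. Sup. 36 (2003),
525--551.

\bibitem{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on
surfaces of variable curvature, J. Amer. Math. Soc. 35 (2022), 361--465.

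\bibitem{FS} E. Feireisl and F. Simondon, Convergence for semilinear degenerate
parabolic equations in several space dimensions, J. Dynam. Differential Equations 12
(2000), 647--673.

\bibitem{HR92} J. K. Hale and G. Raugel, Convergence in gradient-like systems with
applications to PDE, Z. Angew. Math. Phys. 43 (1992), 63--124.

\bibitem{HR03} J. K. Hale and G. Raugel, Regularity, determining modes and Galerkin
methods, J. Math. Pures Appl. 82 (2003), 1075--1136.

\bibitem{HJ99} A. Haraux and M. A. Jendoubi, Convergence of bounded weak solutions of
the wave equation with dissipation and analytic nonlinearity, Calc. Var. Partial
Differential Equations 9 (1999), 95--124.

\bibitem{HJ15} A. Haraux and M. A. Jendoubi, The convergence problem for dissipative
autonomous systems, Springer, 2015; arXiv:1502.06841.

\bibitem{Je} M. A. Jendoubi, Convergence of global and bounded solutions of the wave
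equation with linear dissipation and analytic nonlinearity, J. Differential Equations
144 (1998), 302--312.

\bibitem{JP} M. A. Jendoubi and P. Pol\'a\v cik, Non-stabilizing solutions of
semilinear hyperbolic and elliptic equations with damping, Proc. Roy. Soc. Edinburgh
Sect. A 133 (2003), 1137--1153.

\bibitem{JiLi} Z. Jiao and X. Li, Non-convergence and convergence of bounded solutions
to semilinear wave equation with dissipative boundary condition, arXiv:2506.13165.

\bibitem{Jin} L. Jin, Damped wave equations on compact hyperbolic surfaces, Comm. Math.
Phys. 373 (2020), 771--794.

\bibitem{JL13} R. Joly and C. Laurent, Stabilization for the semilinear wave equation
with geometric control condition, Anal. PDE 6 (2013), 1089--1119; arXiv:1205.2459.

\bibitem{JL20} R. Joly and C. Laurent, Decay of semilinear damped wave equations: cases
without geometric control condition, Ann. H. Lebesgue 3 (2020), 1241--1289;
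arXiv:1901.06169.

\bibitem{LaLo} C. Laurent and C. Loyola, Global propagation of analyticity and unique
continuation for semilinear waves, preprint, 2024.

\bibitem{LeLe} M. L\'eautaud and N. Lerner, Energy decay for a locally undamped wave
equation, Ann. Fac. Sci. Toulouse Math. 26 (2017), 157--205.

\bibitem{Lo} S. \L ojasiewicz, Une propri\'et\'e topologique des sous-ensembles
analytiques r\'eels, in: Les \'equations aux d\'eriv\'ees partielles, CNRS, Paris,
1963, 87--89.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with
applications to geometric problems, Ann. of Math. 118 (1983), 525--571.

\bibitem{WZ} H. Wu and S. Zheng, Convergence to equilibrium for the damped semilinear
wave equation with critical exponent and dissipative boundary condition, Quart. Appl.
Math. 64 (2006), 167--188.

\bibitem{Zu} E. Zuazua, Exponential decay for the semilinear wave equation with locally
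distributed damping, Comm. Partial Differential Equations 15 (1990), 205--235.

\end{thebibliography}

\end{document}
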